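\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Corollary}{Corollary}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Second derivative estimates]{On sharp second derivative estimates for Hessian and Monge--Amp\`ere equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the optimal integrability of the second derivatives of solutions of the $k$-Hessian equations, $2\le k\le n$, when the right hand side is only measurable and lies between positive constants $m$ and $M$. Solutions with zero boundary values belong to $W^{2,p}_{loc}$ for every $p<(\sqrt M+\sqrt m)/(\sqrt M-\sqrt m)$, and in general for no other $p$. The exponent depends on neither $k$ nor the dimension. For $k=n$ this is the sharp form of the estimates of Caffarelli and of De Philippis, Figalli, Savin and Schmidt. We obtain the same exponent for the complex Monge--Amp\`ere equation on compact K\"ahler manifolds, and deduce $W^{2,p}$ regularity for all $p$ when the density is continuous and $C^{2,\alpha}$ regularity when it is H\"older continuous. The proofs rest on a monotonicity formula for a parabolic flow.
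\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the integrability of the second derivatives of solutions of the Hessian equations
\begin{equation}\label{eq}
S_k(D^2u)=f,\qquad 2\le k\le n,
\end{equation}
in a domain $\Omega\subset\mathbb R^n$. We assume only that $f$ is measurable and that, for constants $0<m<M$,
\begin{equation}\label{bounds}
m\le f\le M.
\end{equation}
Here $S_k(r)$ is the $k$th elementary symmetric function of the eigenvalues of the symmetric matrix $r$, so that $k=n$ gives the Monge--Amp\`ere equation. The equation is elliptic in the G\aa rding cone $\Gamma_k=\{S_1>0,\dots,S_k>0\}$. By a solution we mean a continuous $k$-convex function whose Hessian measure, in the sense of Trudinger and Wang \cite{TW1,TW2}, is $f\,dx$. For $k=n$ these are the Aleksandrov solutions.

Equations \eqref{eq} are the extremal equations for the linear operators $\mathcal A.D^2$ of Kuo and Trudinger \cite{KT,T}, whose coefficients lie in the dual cone $\Gamma_k^*$. Indeed, set
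$$\rho_k=\Big(S_k\big/\tbinom nk\Big)^{1/k},\qquad \rho_k^*(\mathcal A)=\inf\{\tfrac1n\mathcal A.r\ |\ r\in\Gamma_k,\ \rho_k(r)\ge1\}.$$
Then $n\rho_k(r)$ is the minimum of $\mathcal A.r$ subject to $\rho_k^*(\mathcal A)=1$. These operators need not be uniformly elliptic, but they obey the maximum principle
\begin{equation}\label{KT}
\sup_\Omega v\le\sup_{\partial\Omega}v+C\Big\|\frac{(\mathcal A.D^2v)^-}{\rho_k^*(\mathcal A)}\Big\|_{L^q(\Omega)},\qquad q\ge k,\quad q>n/2,
\end{equation}
in bounded domains. In \cite{T} it is extended to operators with drift by means of a first derivative estimate for $k$-convex functions. For uniformly elliptic operators, the best exponent in the maximum principle has recently been found by Chen, Trudinger and Wang \cite{CTW} and by Hung and Wu \cite{HW}, which settles Pucci's conjecture. We solve the problem of the best exponent for the second derivatives in \eqref{eq}. The answer is
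\begin{equation}\label{pstar}
p^*=\frac{\sqrt M+\sqrt m}{\sqrt M-\sqrt m}.
\end{equation}

\begin{Theorem}\label{T1}
Let $\Omega$ be a bounded domain which is either convex, or smooth and uniformly $(k-1)$-convex. Let $u\in C^0(\bar\Omega)$ be a solution of \eqref{eq}, \eqref{bounds} with $u\ge0$ on $\partial\Omega$, and write $\Omega_\delta=\{u<-\delta\}$. Then for $1<p<p^*$ and $\delta>0$,
\begin{equation}\label{main}
\|D^2u\|_{L^p(\Omega_{2\delta})}\le C,
\end{equation}
where $C$ depends on $n,k,p,m,M,\delta$, $\operatorname{diam}\Omega$, $\sup|u|$ and $\operatorname{dist}(\Omega_\delta,\partial\Omega)$. In particular $u\in W^{2,p}_{loc}(\Omega)$ if $u=0$ on $\partial\Omega$.

For all $2\le k\le n$ and $0<m<M$ there is a solution in the unit ball, vanishing on the boundary, which is not in $W^{2,p^*}_{loc}$.
\end{Theorem}

For $k=n$, Caffarelli \cite{C90} proved \eqref{main} when $M/m$ is close to $1$, depending on $n$ and $p$, and Wang \cite{W} showed that for large $M/m$ the exponent must be close to $1$. For arbitrary $M/m$, De Philippis and Figalli \cite{DF} proved $W^{2,1}$ regularity. This was improved to $W^{2,1+\varepsilon}$, with some $\varepsilon=\varepsilon(n,M/m)>0$, by De Philippis, Figalli and Savin \cite{DFS} and by Schmidt \cite{S}. In the plane the optimal exponent was recently determined by Lu, Yan, Yu and Zhou \cite{LYYZ}, who also prove a weak type estimate at the endpoint. We do not consider weak type estimates here. For recent work on $W^{2,p}$ regularity when $k<n$, see Lyu \cite{Lyu}. To our knowledge the optimal exponent was not known in any dimension $n\ge3$. When $k\ge3$ some condition at the boundary is needed even for $W^{2,1+\varepsilon}$ regularity, by the examples of Mooney \cite{M}.

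Our proof does not use the geometry of convex sections, and for this reason it also applies in the complex case. Let $(X,\omega)$ be a compact K\"ahler manifold of complex dimension $n\ge2$, with a smooth positive volume form $dV$, and consider
\begin{equation}\label{cma}
(\omega+i\partial\bar\partial\varphi)^n=f\,dV,\qquad \sup_X\varphi=0.
\end{equation}

\begin{Theorem}\label{T2}
Let $\varphi$ be a continuous $\omega$-plurisubharmonic solution of \eqref{cma}, with $f$ satisfying \eqref{bounds}. Then for $1<p<p^*$,
\begin{equation}\label{main2}
\|\varphi\|_{W^{2,p}(X)}\le C,
\end{equation}
where $C$ depends on $X,\omega,dV,p,m$ and $M$. On a flat torus of any dimension $n\ge2$, the solution need not lie in $W^{2,p^*}$.
\end{Theorem}

For bounded $f$, the solution of \eqref{cma} is H\"older continuous by a theorem of Ko\l odziej \cite{K08}. The earlier second derivative estimates known to us require derivatives of $f$, as in Yau \cite{Y} and Chen and He \cite{CH}, or an equation for $f$, as in Chen and Cheng \cite{CC}, or closeness to a smooth solution, as in Cheng and Xu \cite{CX}. In Section 6 we deduce from Theorem \ref{T2} the analogues for \eqref{cma} of Caffarelli's $W^{2,p}$ and $C^{2,\alpha}$ theorems.

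The idea of the proofs is to deform $u$ by a flow $u_t=\chi(S_k(D^2u))$, which preserves \eqref{bounds}, and to follow a weighted form $I(t)$ of the integral $\int(\Delta u)^p\Phi(f)$. We show that if $\Phi>0$, and both $\Phi$ and $f^p\Phi$ are strictly concave, then $\chi$ can be chosen so that
\begin{equation}\label{ode}
\frac{dI}{dt}\ge cI^{1+\nu}-C,\qquad 0\le t\le1,
\end{equation}
with positive constants $c,\nu,C$. Such a $\Phi$ exists when $p<p^*$. Since the flow stays smooth, $I$ cannot blow up, and this bounds its \emph{initial} value. Explicitly, if $cI(0)^{1+\nu}\ge2C$, then $I$ increases and $(I^{-\nu})_t\le-c\nu/2$. Hence \eqref{ode} implies
\begin{equation}\label{I0}
I(0)\le\max\{(2C/c)^{1/(1+\nu)},\ (2/c\nu)^{1/\nu}\}.
\end{equation}

In linear problems, the use of separately concave functions goes back to Burkholder \cite{B}, and their combination with the heat flow to Nazarov and Volberg \cite{NV}. Integrals of powers of the Laplacian with weights depending on $f$ appear in \cite{CC}. Our flows are in general not concave, and for their existence we follow the scheme of Picard and Zhang \cite{PZ}. The localisation adapts the Pogorelov estimate of Chou and Wang \cite{CW}.

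Section 2 contains the monotonicity formula. The estimates \eqref{main} and \eqref{main2} are proved in Sections 3 and 4, and the examples are constructed in Section 5.

\section{A monotonicity formula}

Fix $1<p<p^*$ and put $\kappa=(p+1)/(p-1)$. The condition $p<p^*$ is equivalent to $M/m<\kappa^2$.

\begin{Lemma}\label{LPhi}
There is a smooth positive function $\Phi$ on $[m,M]$ with $\Phi_{ff}<0$ and $(f^p\Phi)_{ff}<0$.
\end{Lemma}

\begin{proof}
After scaling the variable we may suppose $[m,M]\subset(1/\kappa,\kappa)$. Let
$$\Phi_0=f^{-p}(\kappa f-1)\quad(f\le1),\qquad \Phi_0=\kappa-f\quad(f\ge1).$$
This function is positive on $[m,M]$, and both one-sided derivatives at $f=1$ equal $-1$. For $f\le1$, the function $f^p\Phi_0$ is affine and $(\Phi_0)_{ff}=p(p+1)f^{-p-2}(f-1)\le0$. For $f\ge1$, the function $\Phi_0$ is affine and $(f^p\Phi_0)_{ff}=p(p+1)f^{p-2}(1-f)\le0$. In particular $\Phi_0\in C^2$. We take for $\Phi$ a smooth function close in $C^2$ to $\Phi_0-\varepsilon f^2$, with $\varepsilon>0$ small.
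\end{proof}

From now on $\psi=\log f$, and primes denote derivatives with respect to $\psi$. The two concavity conditions then read
\begin{equation}\label{A}
A_0:=\Phi'-\Phi''>0,\qquad A_1:=-\Phi''-(2p-1)\Phi'-p(p-1)\Phi>0.
\end{equation}
We define the speed $\chi$ of the flow and a multiplier $\theta$ by
\begin{equation}\label{chi}
\chi=\kappa\int_m^f\Phi^{\kappa-1}df,\qquad s=\chi'=\kappa f\Phi^{\kappa-1},\qquad\theta=f\Phi^\kappa.
\end{equation}
Thus $\chi\ge0$ and $s,\theta>0$ on $[m,M]$, and
\begin{equation}\label{rel}
\theta'-\theta=s\Phi',\qquad s\Phi=\kappa\theta.
\end{equation}
We extend $\chi$ smoothly to all $f>0$, with positive derivative. For the existence of the flow we shall need the inequality
\begin{equation}\label{sigma}
\sigma'\le-1-|\sigma|\quad\text{for }m\le f\le M,\qquad\text{where }\sigma=s'/s.
\end{equation}
To see it, write $\Phi'=(p-1)y\Phi$, so that $\sigma=1+2y$. The conditions \eqref{A} become $y'<y-(p-1)y^2$ and $y'<-(1+y)-(p-1)(1+y)^2$, which give $\sigma'<\sigma-1$ and $\sigma'<-\sigma-1$.

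We state the monotonicity formula in a form which covers both theorems. Suppose that a manifold carries smooth positive measures $dx$ and $dV=g\,dx$ and an elliptic operator $\Delta$, all independent of $t$. Suppose also that we are given smooth functions $a>0$ and $f\in[m,M]$ and an elliptic operator $L$, all depending smoothly on $t$. We assume that, for compactly supported $v$,
\begin{equation}\label{parts}
\int v\Delta z\,dx=-\int Dv\cdot Dz\,dx,\qquad\int vLz\,f\,dV=-\int\langle Dv,Dz\rangle f\,dV,
\end{equation}
for two inner products on covectors, with norms $|\xi|$ and $\|\xi\|$ respectively. Finally we assume
\begin{equation}\label{struct}
|\xi|^2\le a\|\xi\|^2,\qquad a_t=\Delta\chi,\qquad\psi_t=L\chi.
\end{equation}
For an auxiliary function $h$, set
\begin{equation}\label{R}
\begin{gathered}
w=\log a+h,\qquad I(t)=\int e^{pw}\Phi\,dV,\\
R=Lw+\|Dw\|^2-a^{-1}\big(\Delta\psi+|Dw|^2\big).
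\end{gathered}
\end{equation}
In our applications either the manifold is compact and $h$ is smooth, or $e^h$ has compact support and is a smooth positive multiple of $(\eta^+)^\beta$, with $\eta$ smooth and $\beta\ge4$. In the second case integrals are taken over $\{\eta>0\}$. In neither case do boundary terms arise.

\begin{Lemma}\label{Lmono}
There are positive constants $c_0,C_0$, depending only on $p,m,M$, such that
\begin{equation}\label{mono}
\begin{aligned}
\frac{dI}{dt}\ge\int e^{pw}\Big\{&c_0\big(\|Dw\|^2+\|D\psi\|^2\big)+p\theta R\\
&+p\Phi h_t-\frac{C_0}a|D(h+\log g)|^2\Big\}dV.
\end{aligned}
\end{equation}
\end{Lemma}

\begin{proof}
All integrals in this proof are with respect to $e^{pw}dV$. Write $N(\xi)=\|\xi\|^2-|\xi|^2/a\ge0$. Using \eqref{struct}, and adding and subtracting $p\theta R$, we have
$$\frac{dI}{dt}=\int\Big\{p\theta R+p\Phi h_t-p\theta N(Dw)+(\Phi'L\chi-p\theta Lw)+\frac pa(\Phi\Delta\chi+\theta\Delta\psi)\Big\}.$$
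Since $D\chi=sD\psi$, the second formula in \eqref{parts} gives
$$\int(\Phi'L\chi-p\theta Lw)=\int\Big\{p^2\theta\|Dw\|^2+p(\theta'-\theta-s\Phi')\langle Dw,D\psi\rangle+sA_0\|D\psi\|^2\Big\},$$
and the middle term vanishes by \eqref{rel}. Since $e^{pw}/a=e^{(p-1)w+h}$, the first formula in \eqref{parts} gives
\begin{align*}
\int\frac pa(\Phi\Delta\chi+\theta\Delta\psi)=-\int\frac pa\Big\{&(s\Phi+\theta)\big[(p-1)Dw+D(h+\log g)\big]\cdot D\psi\\
&+(s\Phi'+\theta')|D\psi|^2\Big\}.
\end{align*}
By \eqref{rel} and the value of $\kappa$,
$$(p-1)(s\Phi+\theta)=2p\theta,\qquad sA_0-p(s\Phi'+\theta')=p^2\theta+sA_1.$$
Collecting terms, we arrive at the identity
$$\frac{dI}{dt}=\int\Big\{Q+p\theta R+p\Phi h_t-\frac pa(s\Phi+\theta)D(h+\log g)\cdot D\psi\Big\},$$
where
$$Q=p(p-1)\theta N(Dw)+sA_0N(D\psi)+\frac1a\Big(p^2\theta|Dw-D\psi|^2+sA_1|D\psi|^2\Big).$$
By \eqref{A} we have $Q\ge2c_0(\|Dw\|^2+\|D\psi\|^2)$ for some $c_0>0$, and \eqref{mono} follows from Cauchy's inequality.
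\end{proof}

\section{Proof of Theorem 1.1}

For $r\in\Gamma_k$ write $F^{ij}=\partial\log S_k/\partial r_{ij}$, $L=F^{ij}D_{ij}$ and $\mathcal T=\sum F^{ii}$. We denote by $(\lambda|i)$ the vector $\lambda$ with its $i$th entry deleted, and put $q_l=S_l/S_{l-1}$. The following facts are standard; see \cite{CNS,HS,TW2}. The function $S_k^{1/k}$ is concave on $\Gamma_k$, and $|r|\le S_1(r)$ there. The matrix $[F^{ij}]$ is positive and lies in the dual cone, and $F^{ij}r_{ij}=k$. If $r$ is diagonal with entries $\lambda$, then $F^{ii}=S_{k-1}(\lambda|i)/S_k(\lambda)$, which is largest when $\lambda_i$ is smallest. If $\mu\in\Gamma_l$, then $(\mu|j)\in\Gamma_{l-1}$. The quotient $q_l$ is concave on $\Gamma_{l-1}$, where $\Gamma_0$ is the whole space.

We also note that, for $\mu\in\Gamma_l$ with at most $n$ entries,
\begin{equation}\label{del}
q_l(\mu|j)\le q_l(\mu)+n\mu_j^-.
\end{equation}
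For $\mu_j\ge0$ this follows from Newton's inequality for $(\mu|j)$. For $\mu_j<0$ we raise $\mu_j$ to zero and use the bound $\partial_jq_l\le S_{l-1}(\mu|j)/S_{l-1}(\mu)\le n$, valid in $\Gamma_l$.

Our first lemma controls the third order terms. For $\lambda\in\Gamma_k$ and $\xi\in\mathbb R^n$, let
$$B_i(\xi)=-\frac{d^2}{d\tau^2}\log S_k(\lambda+\tau\xi)\Big|_{\tau=0}+2\sum_{j\ne i}\frac{S_{k-2}(\lambda|ij)}{S_k(\lambda)}\,\xi_j^2.$$

\begin{Lemma}\label{Lalg}
Let $\lambda\in\Gamma_k$ and $a=S_1(\lambda)$. Then for every $i$,
\begin{equation}\label{alg1}
aF^{ii}\ge1,\qquad B_i(\xi)\ge a^{-2}S_1(\xi)^2.
\end{equation}
Moreover there is $\delta_0=\delta_0(n,k)>0$ such that, if $\lambda_i\le\delta_0a$, $\min_j\lambda_j\ge-\delta_0a$ and $S_k(\lambda)\le(\delta_0a)^k$, then
\begin{equation}\label{alg2}
B_i(\xi)\ge\frac5{4a}F^{ii}S_1(\xi)^2.
\end{equation}
\end{Lemma}

\begin{proof}
By homogeneity we may take $a=1$. Sums will run over $j\ne i$, and dots denote derivatives in the direction $\xi$. Put $\mu=(\lambda|i)\in\Gamma_{k-1}$ and
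$$q=q_k(\mu),\qquad y=\lambda_i+q=\frac1{F^{ii}},\qquad G_j=\frac{S_{k-2}(\mu|j)}{S_{k-1}(\mu)}=\frac1{\lambda_j+q_{k-1}(\mu|j)}.$$
Both $y$ and $G_j$ are positive. The usual identities for symmetric functions give
\begin{equation}\label{G}
\sum G_j=\frac{n-k+1}{q_{k-1}(\mu)},\qquad\sum G_j\lambda_j=k-1,\qquad\sum G_j\lambda_j^2=S_1(\mu)-kq.
\end{equation}
As $S_1(\mu)>0$, the last identity shows that $q\le S_1(\mu)$, that is, $y\le1$. The second inequality in \eqref{alg1} holds because $\log(S_k/S_1)=\log q_2+\dots+\log q_k$ is concave.

To prove \eqref{alg2}, we differentiate the last identity in \eqref{G}, as in \cite{HS}. With $\zeta_j=\xi_j+\lambda_j\dot G_j/G_j$, the concavity of $1/G_j$ yields
\begin{equation}\label{qdot}
k\dot q=\sum\xi_j-\sum G_j\lambda_j(\xi_j+\zeta_j),\qquad-k\ddot q\ge2\sum G_j\zeta_j^2.
\end{equation}
Since $S_k(\lambda)=yS_{k-1}(\mu)$ and $\log S_{k-1}$ is concave, it follows that
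\begin{equation}\label{yB}
yB_i(\xi)\ge\frac{\dot y^2}y+2\sum G_j\xi_j^2+\frac2k\sum G_j\zeta_j^2.
\end{equation}
We have $q>-\lambda_i\ge-\delta_0$, while $q\le C\delta_0$ by \eqref{del} and Maclaurin's inequality. Here and below $C=C(n,k)$. Hence $y\le C\delta_0$, and both $\sum\lambda_j$ and $\sum G_j\lambda_j^2$ are at most $1+C\delta_0$.

Suppose first that $q_{k-1}(\mu)\ge\delta_0$. Direct differentiation gives $\partial_jq=1-G_j(\lambda_j+q)$, so that
$$S_1(\xi)=\dot y+\sum G_j(\lambda_j+q)\xi_j.$$
By \eqref{yB}, the Cauchy--Schwarz inequality and \eqref{G},
$$S_1(\xi)^2\le yB_i(\xi)\Big\{y+\frac12\sum G_j(\lambda_j+q)^2\Big\}\le\Big(\frac12+C\delta_0\Big)yB_i(\xi).$$
Suppose next that $q_{k-1}(\mu)<\delta_0$. Then $\sum1/G_j\le1+C\delta_0$ by \eqref{del}. This time we use \eqref{qdot} to write
$$S_1(\xi)=\dot y+\frac1k\sum(k-1+G_j\lambda_j)\xi_j+\frac1k\sum G_j\lambda_j\zeta_j,$$
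and obtain
\begin{align*}
S_1(\xi)^2&\le yB_i(\xi)\Big\{y+\frac1{2k^2}\sum\frac{(k-1+G_j\lambda_j)^2}{G_j}+\frac1{2k}\sum G_j\lambda_j^2\Big\}\\
&\le\Big(\frac12+\frac1{2k}+C\delta_0\Big)yB_i(\xi).
\end{align*}
As $k\ge2$, in both cases the factor is at most $4/5$ when $\delta_0$ is small.
\end{proof}

Next we need a gradient bound which involves no derivatives of $f$. We obtain it by the method of Ishii and Lions \cite{IL}.

\begin{Lemma}\label{Lgrad}
Let $u\in C^2(\bar B_\rho(0))$ satisfy $D^2u\in\Gamma_k$, $S_k(D^2u)\le M$ and $|u|\le K$. Then $|Du(0)|\le C(n,k,M,K,\rho)$.
\end{Lemma}

\begin{proof}
We may take $\rho=1$. For $N\ge64nK$, suppose that
$$u(x)-u(y)-N\big(|x-y|-\tfrac14|x-y|^2\big)-2K(|x|^2+|y|^2)$$
has a positive maximum on $\bar B_1\times\bar B_1$. It is attained at interior points $x\ne y$. Let $e=(x-y)/|x-y|$, and let $J$ be the reflection in $e^\perp$. The second variations in the directions $(e,0)$ and $(\xi,J\xi)$ give
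$$D_{ee}u(x)\le-\tfrac12N+4K,\qquad D^2u(x)-JD^2u(y)J\le-2Ne\otimes e+8K\,\mathrm{Id}.$$
Put $r_\tau=D^2u(x)+\tau(\frac14Ne\otimes e-8K\,\mathrm{Id})$ for $0\le\tau\le1$. Then $r_\tau e\cdot e\le0$ and $r_1\le JD^2u(y)J$. As long as $r_\tau\in\Gamma_k$, concavity and monotonicity give
$$S_{k-1}(r_\tau)\le S_{k-1}\big(\tfrac12(r_\tau+Jr_\tau J)\big)\le S_{k-1}(r_\tau|_{e^\perp}),$$
and the last quantity is the derivative of $S_k$ in the direction $e\otimes e$. Hence, by Maclaurin's inequality,
$$\frac d{d\tau}S_k(r_\tau)\ge(\tfrac14N-8nK)S_{k-1}(r_\tau)\ge cNS_k(r_\tau)^{1-1/k}.$$
So $r_\tau$ remains in $\Gamma_k$, and $M\ge S_k(r_1)\ge(cN/k)^k$. For large $N$ this is impossible. The maximum is then nonpositive, and taking $y=0$, $x\to0$, we get $|Du(0)|\le N$.
\end{proof}

We shall run the flow on a flat torus $\mathbb T$, so that no boundary estimates are needed. The following statement is purely qualitative.

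\begin{Lemma}\label{Lflow}
Let $u_0$, $b$ and $g>0$ be smooth functions on $\mathbb T$. For a function $u$, write $r=D^2u+b\,\mathrm{Id}$ and $f=S_k(r)/g$. Suppose that $r\in\Gamma_k$ and $m\le f\le M$ when $u=u_0$. Then the problem
\begin{equation}\label{flow}
u_t=\chi(f),\qquad u(\cdot,0)=u_0,
\end{equation}
has a smooth solution on $\mathbb T\times[0,1]$, with $r\in\Gamma_k$ and $m\le f\le M$.
\end{Lemma}

\begin{proof}
The equation is parabolic, so a solution exists for a short time, and it suffices to prove a priori estimates. In this proof constants may depend on $u_0$, $b$ and $g$. The function $z=u_t$ satisfies $z_t=sLz$. Thus the bounds on $f$ persist, and $0\le u-u_0\le\chi(M)$.

Let $a=S_1(r)$, which has a positive lower bound. Differentiating $\psi=\log S_k(r)-\log g$ twice and using concavity, we get $La\ge\Delta\psi-C(1+\mathcal T)$. For some $c>0$ the matrix $D^2u_0+(b-c)\mathrm{Id}$ lies in $\Gamma_k$, so that $L(u_0-u)\ge c\mathcal T-k$. Hence for large $A$, the function
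$$\tilde a=a+A(u_0-u+\chi(M))\ge a$$
satisfies $L\tilde a\ge\Delta\psi-C$ and $\tilde a_t\le\Delta\chi$. Put $v=\log\tilde a$ and $\|\xi\|^2=F^{ij}\xi_i\xi_j$. Using \eqref{alg1}, we then have
\begin{equation}\label{v}
v_t\le\frac{\Delta\chi}{\tilde a}+C,\qquad Lv+\|Dv\|^2\ge\frac{\Delta\psi}{\tilde a}-C,\qquad|\xi|^2\le\tilde a\|\xi\|^2.
\end{equation}
Now $\Delta\chi=s(\Delta\psi+\sigma|D\psi|^2)$ and $\psi_t=s(L\psi+\sigma\|D\psi\|^2)$. Therefore $V=v-\frac12\log s$ satisfies
$$V_t-sLV\le s\Big\{\|Dv\|^2+\Big(\sigma^+-\frac{\sigma^2}2+\frac{\sigma'}2\Big)\|D\psi\|^2\Big\}+C.$$
At a spatial maximum of $V$ we have $Dv=\frac12\sigma D\psi$. The expression in braces is then $(\sigma^+-\sigma^2/4+\sigma'/2)\|D\psi\|^2$, which is nonpositive by \eqref{sigma}. So $V$, and with it $a$, is bounded above.

Consequently $r$ stays in a compact subset of $\Gamma_k$, and $L$ is uniformly elliptic. The Krylov--Safonov estimate, applied to $z$, gives a H\"older bound for $f$. At each time, the estimate of \cite{C89} for the concave equation $S_k^{1/k}(r)=(fg)^{1/k}$ then bounds $u$ in $C^{2,\alpha}(\mathbb T)$ for some $\alpha>0$. Since $u_t$ is bounded, interpolation gives a H\"older bound for $D^2u$ in $t$ as well. Bounds for all higher derivatives follow from the Schauder theory.
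\end{proof}

We now prove the main estimate for smooth solutions. Let $\Omega$ be any bounded open set, and let $u\in C^\infty(\Omega)$ be a bounded $k$-convex solution of \eqref{eq}, \eqref{bounds} such that $\Omega^-=\{u<0\}$ has distance at least $d>0$ from $\partial\Omega$. We claim that, for some $\beta=\beta(k,p,m,M)$,
\begin{equation}\label{weighted}
\int_{\Omega^-}|u|^{\beta p}|D^2u|^p\le C,
\end{equation}
where $C$ depends only on $n,k,p,m,M,d$, $\operatorname{diam}\Omega$ and $\sup|u|$. In the rest of this section, constants depend only on these quantities.

Regard $\Omega$ as a subset of a large torus, and let $\Omega'$ be the $d/2$-neighbourhood of $\Omega^-$. Choose $\zeta\in C_0^\infty(\Omega)$ with $0\le\zeta\le1$ and $\zeta=1$ on an open set $\Omega''\supset\bar\Omega'$, and put $u_0=\zeta u$. Choose a smooth $b\ge0$, vanishing on $\Omega'$ and so large outside $\Omega''$ that $r_0=D^2u_0+b\,\mathrm{Id}\in\Gamma_k$ everywhere. With
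$$g=\frac{S_k(r_0)}{\zeta f+(1-\zeta)m},$$
Lemma \ref{Lflow} applies. We denote the solution of \eqref{flow} again by $u$, and from here on work only in $\Omega'$, where $b=0$ and $g=1$.

As $0\le u_t\le\chi(M)$, the set where $u(\cdot,t)<0$ stays inside $\Omega^-$. By Lemma \ref{Lgrad} there is a constant $K\ge1$ with $|u|+|Du|\le K$ on $\Omega^-\times[0,1]$. The matrix $fF^{ij}=\partial S_k/\partial r_{ij}$ is divergence free. Together with \eqref{alg1}, this shows that \eqref{parts} and \eqref{struct} hold with $a=\Delta u$ and $\|\xi\|^2=F^{ij}\xi_i\xi_j$. We apply Lemma \ref{Lmono} with
$$h=\beta\log\eta+\frac\gamma2|Du|^2,\qquad\eta=-u.$$
We first fix $\varepsilon\in(0,1)$ with $\varepsilon p\max\theta\le c_0$, and then $\beta\ge\max\{12/\varepsilon,2k+2\}$. The constant $\gamma\in(0,\varepsilon/16K^2]$ will be chosen last.

At a point where $\eta>0$, rotate coordinates so that $D^2u$ is diagonal with entries $\lambda_i$, and set $E=\sum F^{ii}\lambda_i^2$. By \eqref{alg1}, $E\ge a/n$. For a symmetric matrix $\Xi$, the second derivative of $S_k$ in the direction $\Xi$ is $\sum_{i\ne j}S_{k-2}(\lambda|ij)(\Xi_{ii}\Xi_{jj}-\Xi_{ij}^2)$. We differentiate $\psi=\log S_k(D^2u)$ twice and discard the nonnegative terms involving $u_{ijl}$ with three distinct indices. This gives
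$$La\ge\Delta\psi+\sum_iB_i,\qquad B_i=B_i(u_{11i},\dots,u_{nni}).$$
Also $Lu=k$ and $\frac12L|Du|^2=E+Du\cdot D\psi$. Writing $Z=D\log a$, we obtain
\begin{equation}\label{R1}
R\ge\sum_iR_i+\gamma E+\gamma Du\cdot D\psi-\frac{k\beta}\eta,
\end{equation}
where
$$R_i=\frac{B_i}a-F^{ii}Z_i^2+\Big(F^{ii}-\frac1a\Big)w_i^2-\beta F^{ii}\frac{\eta_i^2}{\eta^2},\qquad w_i=Z_i+\beta\frac{\eta_i}\eta+\gamma u_i\lambda_i.$$
By \eqref{alg1} we have $B_i\ge Z_i^2$, and by Cauchy's inequality
$$Z_i^2\le(1+\varepsilon)w_i^2+\frac{4K^2}\varepsilon\big(\beta^2\eta^{-2}+\gamma^2\lambda_i^2\big).$$
Hence for every $i$,
\begin{equation}\label{Ri}
R_i\ge-F^{ii}\Big(\varepsilon w_i^2+\frac\gamma4\lambda_i^2\Big)-C_1\frac{F^{ii}}{\eta^2}.
\end{equation}
To deal with the last term, put $N=(4nC_1/\gamma)^{1/2}$ and $N'=\delta_0^{-1}\max\{N,KM^{1/k}\}$. There are three cases.

(i) If $\lambda_i\ge N/\eta$ or $\min_j\lambda_j\le-N/\eta$, then $E\ge F^{ii}N^2/\eta^2$, so that $C_1F^{ii}/\eta^2\le\gamma E/4n$.

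(ii) If $a\le N'/\eta$, then $F^{ii}\le Ca^{k-1}$ gives $C_1F^{ii}/\eta^2\le C\eta^{-k-1}$.

(iii) Otherwise \eqref{alg2} applies, and $B_i/a\ge\frac54F^{ii}Z_i^2$. Using the formula for $w_i$ to eliminate $\eta_i/\eta$, we get
$$R_i\ge F^{ii}\Big\{\frac14Z_i^2-\frac3\beta\big(w_i^2+Z_i^2+K^2\gamma^2\lambda_i^2\big)\Big\}.$$
By the choice of $\beta$ and $\gamma$, \eqref{Ri} then holds without its last term.

Substituting in \eqref{R1}, we conclude that
$$R\ge\frac{\gamma a}{2n}-\varepsilon\|Dw\|^2+\gamma Du\cdot D\psi-C\eta^{-k-1}.$$
For the other terms in \eqref{mono} we use $|D^2u|\le a$ and the positive lower bound for $a$ given by Maclaurin's inequality. We have
$$h_t=-\frac{\beta\chi}\eta+\gamma sDu\cdot D\psi,\qquad\frac{|Dh|^2}a\le\frac C{\eta^2}+2K^2\gamma^2a,$$
and $|Du\cdot D\psi|\le K\sqrt a\,\|D\psi\|$. Thus \eqref{mono} and Cauchy's inequality give
$$\frac{dI}{dt}\ge\int e^{pw}\big\{(c_2\gamma-C_2\gamma^2)a-C\eta^{-k-1}\big\},$$
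with positive constants $c_2,C_2$ independent of $\gamma$. We now fix $\gamma$ so small that the coefficient of $a$ is positive. The negative term can be absorbed except where $a\le C\eta^{-k-1}$. On that set $e^{pw}\eta^{-k-1}$ is bounded, because $\beta p\ge(k+1)(p+1)$. As $e^w\le Ca$, H\"older's inequality yields
$$\frac{dI}{dt}\ge c\int e^{(p+1)w}-C\ge c'I^{1+1/p}-C.$$
This is \eqref{ode}, and \eqref{weighted} follows from \eqref{I0}.

It remains to pass to a general solution $u$ as in Theorem \ref{T1}. We use only the fact that $\Omega_\delta$ has positive distance $d$ from $\partial\Omega$. If $\Omega$ is convex, we replace it by a smooth uniformly convex subdomain containing the $d/2$-neighbourhood of $\Omega_\delta$. So we may assume that $\Omega$ is smooth and uniformly $(k-1)$-convex. Take smooth $f_j$ satisfying \eqref{bounds} and converging to $f$ almost everywhere, and smooth boundary values converging uniformly to $u|_{\partial\Omega}$. By \cite{CNS}, the corresponding Dirichlet problems have $k$-convex solutions $u_j\in C^\infty(\bar\Omega)$. The matrix $\mathcal A=nD\rho_k(D^2u_j)$ has $\rho_k^*(\mathcal A)=1$, and by concavity
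$$\mathcal A.D^2(u_l-u_j)\ge n\big(\rho_k(D^2u_l)-\rho_k(D^2u_j)\big).$$
Hence $u_j$ converges uniformly, by \eqref{KT}. By the weak continuity and the comparison principle for Hessian measures \cite{TW1}, the limit is $u$. Applying \eqref{weighted} to $u_j+\sup|u_j-u|+\delta$ and letting $j\to\infty$, we obtain \eqref{main}.

\section{Proof of Theorem 1.2}

Suppose first that $f$ and $\varphi$ are smooth. Write $\omega_\varphi=\omega+i\partial\bar\partial\varphi$, $dx=\omega^n$ and $dV=g\,dx$, and set
$$\Delta=\operatorname{tr}_\omega i\partial\bar\partial,\qquad L=\operatorname{tr}_{\omega_\varphi}i\partial\bar\partial,\qquad a=\operatorname{tr}_\omega\omega_\varphi,\qquad\mathcal T=\operatorname{tr}_{\omega_\varphi}\omega.$$
Since both metrics are K\"ahler, \eqref{parts} holds, the inner products being the real parts of the Hermitian products of $\partial v$ and $\partial z$. Also $\omega_\varphi\le a\omega$, so that $|\xi|^2\le a\|\xi\|^2$. From \eqref{bounds} we have $a\ge c$ and $\mathcal T\ge ca^{1/(n-1)}$.

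We use the classical Aubin--Yau inequality (see \cite{Y}), in the form
$$L\log a\ge-\frac{\operatorname{tr}_\omega\operatorname{Ric}(\omega_\varphi)}a-B\mathcal T,$$
where $B\ge0$ depends only on the curvature of $\omega$. We have $\operatorname{Ric}(\omega_\varphi)=\operatorname{Ric}(\omega)-i\partial\bar\partial(\psi+\log g)$ and $L\varphi=n-\mathcal T$. With $h=-(B+1)\varphi$ and $w=\log a+h$, it follows that
\begin{equation}\label{AY}
R\ge Lw-\frac{\Delta\psi}a\ge\mathcal T-C.
\end{equation}

Now let $\varphi$ evolve by
$$\varphi_t=\chi(f),\qquad f=\omega_\varphi^n/dV.$$
Picard and Zhang \cite{PZ} proved that this flow has a smooth solution for all time, for any smooth $\chi$ with positive derivative. Alternatively, the proof of Lemma \ref{Lflow} applies, since \eqref{v} holds with $v=w$ and $\tilde a=a$, and the $C^{2,\alpha}$ estimate of \cite{YW} can replace that of \cite{C89}. As before, the bounds \eqref{bounds} persist, $0\le\varphi_t\le\chi(M)$, and \eqref{struct} holds. By \cite{K08}, a bound on the density in \eqref{cma} gives a H\"older bound on the solution. So the functions $\varphi(\cdot,t)$, $0\le t\le1$, are bounded in a H\"older norm, in terms of the quantities in Theorem \ref{T2}.

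In what follows, integrals are with respect to $e^{pw}dV$. Lemma \ref{Lmono} and \eqref{AY} give
\begin{equation}\label{K1}
\frac{dI}{dt}\ge\int\big(c_0\|Dw\|^2+c\mathcal T-C\big)-C_3J,\qquad J=\int\frac{|D\varphi|^2}a.
\end{equation}
To estimate $J$, fix $t$ and $\tau\in(0,1)$. By the H\"older bound, there is a smooth $\hat\varphi$ with $|\varphi-\hat\varphi|\le\tau$ and $|D\hat\varphi|\le C_\tau$. Integration by parts gives
$$\int\frac{D\varphi\cdot D(\varphi-\hat\varphi)}a=-\int\frac{\varphi-\hat\varphi}a\Big\{\Delta\varphi+D\varphi\cdot\big[(p-1)Dw+D(h+\log g)\big]\Big\}.$$
Since $|\Delta\varphi|=|a-n|\le Ca$, we infer that
$$J\le\Big(\frac14+C\tau\Big)J+C\tau\int\|Dw\|^2+C'_\tau I,$$
with $C$ independent of $\tau$. For a sufficiently small fixed $\tau$ we therefore have $C_3J\le c_0\int\|Dw\|^2+CI$. Since $e^w$ is comparable to $a$, \eqref{K1} now gives
$$\frac{dI}{dt}\ge\int\big(ca^{1/(n-1)}-C\big)\ge c'I^{1+\nu}-C',\qquad\nu=\frac1{p(n-1)}.$$
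By \eqref{I0}, the function $a=n+\Delta\varphi$ is bounded in $L^p$ at $t=0$. The Calder\'on--Zygmund inequality then gives \eqref{main2}.

For general $f$, choose $m'<m$ and $M'>M$ for which $p$ is still below the exponent \eqref{pstar}. Take smooth $f_j\to f$ in $L^1$, with $m'\le f_j\le M'$ and $\int f_j\,dV=\int\omega^n$. The smooth solutions $\varphi_j$ given by \cite{Y} are bounded in $W^{2,p}$ and in a H\"older norm. A subsequence converges uniformly to a continuous solution of \eqref{cma}, which equals $\varphi$ by the uniqueness theorem in \cite{K03}. This proves \eqref{main2}.

\section{Sharpness of the exponent}

The examples in Theorems \ref{T1} and \ref{T2} come from a staircase laminate of the kind used in \cite{AFS}. For $n=2$, the sharpness of the real estimate is also shown in \cite{LYYZ}. After multiplying $u$ by a constant we may suppose $mM=1$, so that
\begin{equation}\label{sum}
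p^*=\frac1{1-m}+\frac1{M-1}.
\end{equation}
Let $\mathcal O$ be the open set of matrices $r\in\Gamma_k$ with $m<S_k(r)<M$.

We use the following elementary step. Suppose that $D^2u$ equals a constant $r=\tau r^++(1-\tau)r^-$ on a bounded open set $U$, where $0<\tau<1$, and the segment $[r^-,r^+]$ lies in $\mathcal O$ and is parallel to $e_i\otimes e_i$. Add to $u$ the function $j^{-2}\zeta(x)\phi(jx_i)$. Here $\zeta\in C_0^\infty(U)$ takes values in $[0,1]$ and equals $1$ on most of $U$. The function $\phi$ is smooth and periodic, and $r+\phi''e_i\otimes e_i$ lies on the segment and equals $r^+$ on a proportion of each period close to $\tau$. For large $j$ the perturbation is uniformly small, and the new Hessian stays as close to the segment as we wish. It equals $r^+$ on an open set of measure as close to $\tau|U|$ as we wish.

For $x,y>0$, let $r(x,y)=\operatorname{diag}(x,y,1,\dots,1,0,\dots,0)$, with $k-2$ ones and $n-k$ zeros. Then $r(x,y)\in\Gamma_k$ and $S_k(r(x,y))=xy$. Start with $xy=1$, and let $\varepsilon>0$ be small. First move to $r((1+\varepsilon)x,y)$, taking $S_k(r^-)$ close to $m$. Then move to $r((1+\varepsilon)x,y/(1+\varepsilon))$, taking $S_k(r^-)$ close to $M$. By \eqref{sum}, the proportion of volume which survives the two steps can be made arbitrarily close to
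$$\frac{1-m}{1-m+\varepsilon}\cdot\frac{M-1-\varepsilon}{M-1}=1-p^*\varepsilon+O(\varepsilon^2).$$
We repeat the procedure on the surviving set. At a point where the value $r(x,1/x)$ has been reached, all later steps keep $u_{11}\ge mx/2$.

Suppose then that $D^2u=r(1,1)$ on a ball $B$, and let $T>1$. With $\varepsilon$ small, finitely many steps give an arbitrarily small $v\in C_0^\infty(B)$ such that $D^2(u+v)\in\mathcal O$ and
$$\big|\{(u+v)_{11}\ge mx/2\}\cap B\big|\ge\tfrac12x^{-p^*}|B|,\qquad1\le x\le T.$$
Consequently
\begin{equation}\label{log}
\int_B|D^2(u+v)|^{p^*}\ge c|B|\log T.
\end{equation}

Now begin with $u=\frac{c_1}2(|x|^2-1)$ in the unit ball, where $S_k(c_1\mathrm{Id})=1$. The diagonal matrices in $\mathcal O$ form a connected open subset of $\mathbb R^n$. So $c_1\mathrm{Id}$ can be joined to $r(1,1)$ in $\mathcal O$ by finitely many segments parallel to the axes, and each of these can be prolonged slightly backwards. After finitely many steps we thus have $D^2u=r(1,1)$ on a nonempty open set. In a compact part of this set choose disjoint balls $B_l$, $l=1,2,\dots$. In each of them choose $v_l$ as above, with $|v_l|\le2^{-l}$ and with the integral in \eqref{log} at least $1$.

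By weak continuity of Hessian measures, $u+\sum v_l$ solves \eqref{eq} with a density satisfying \eqref{bounds}. It vanishes on the boundary and is not in $W^{2,p^*}_{loc}$. This completes the proof of Theorem \ref{T1}.

For $k=n$, this solution differs from the initial quadratic by a compactly supported function. Extend that function periodically, and regard it as a function of $\operatorname{Re}z$ on a flat complex torus. Up to multiplicative and additive constants it is a solution of \eqref{cma}, \eqref{bounds}, with $dV$ a constant multiple of $\omega^n$. It does not lie in $W^{2,p^*}$, which completes the proof of Theorem \ref{T2}.

\section{Application to Monge--Amp\`ere equations}

In the real case, the boundary condition can be replaced by strict convexity.

\begin{Corollary}
Every strictly convex Aleksandrov solution of $m\le\det D^2u\le M$ in a domain $\Omega\subset\mathbb R^n$ belongs to $W^{2,p}_{loc}(\Omega)$ for all $p<p^*$.
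\end{Corollary}

Indeed, let $B$ be a small ball centred at $x_0$, and let $\ell$ be a supporting affine function at $x_0$. Then $u-\ell-\varepsilon\ge0$ on $\partial B$ for some $\varepsilon>0$, and Theorem \ref{T1} applies to this function. By the strict convexity theorem of \cite{C92}, the corollary covers the optimal transport map, for the quadratic cost, between densities bounded away from zero and infinity on bounded domains, when the target is convex. The map lies in $W^{1,p}_{loc}$ for all $p<p^*$, where $M/m$ is the product of the ratios $\sup/\inf$ of the two densities.

In the complex case we obtain a version of Yau's theorem for data which are not differentiable.

\begin{Corollary}
Let $\varphi$ be a continuous $\omega$-plurisubharmonic solution of \eqref{cma}, with $f$ positive and continuous. Then $\varphi\in W^{2,p}(X)$ for all $p<\infty$. If moreover $f\in C^\alpha(X)$, $0<\alpha<1$, then $\varphi\in C^{2,\alpha}(X)$.
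\end{Corollary}

For the first assertion, choose a smooth positive $\tilde f$ with $1-\varepsilon\le f/\tilde f\le1+\varepsilon$, and apply Theorem \ref{T2} with the volume form $\tilde f\,dV$. The exponent \eqref{pstar} tends to infinity as $\varepsilon\to0$. By the Sobolev embedding, it follows that $\varphi\in C^{1,\beta}(X)$ for all $\beta<1$. Li, Li and Zhang \cite{LLZ} proved that there is $\beta_0(n,\alpha)<1$ such that a plurisubharmonic solution of $\det u_{i\bar j}=f$, with $0<f\in C^\alpha$, is locally in $C^{2,\alpha}$ whenever it lies in $C^{1,\beta}$ for some $\beta>\beta_0$. Applying this to the local potentials of $\omega_\varphi$ gives the second assertion.

\end{document}
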